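\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\riso}{\overset{\sim}{\longrightarrow}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
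\newcommand{\hdag}{{}^{\dagger}}
\newcommand{\RG}[1]{\mathbb{R}\underline{\Gamma}^{\dagger}_{#1}}
\newcommand{\Dcoh}{D^{\mathrm{b}}_{\mathrm{coh}}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Stability of holonomicity by Noether normalization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Caro's theorem that Berthelot's conjectures on the
stability of holonomicity hold on smooth projective formal schemes. It combines
a finite projection of the support with a Mayer--Vietoris splitting. The argument
is local, so it applies to every smooth formal scheme and every divisor.
\end{abstract}

\tableofcontents

\section*{Introduction}

Berthelot's arithmetic $\D$-modules are meant to provide $p$-adic coefficients
with a formalism of six operations. Let $\PP$ be a smooth formal scheme over a
complete discrete valuation ring $\V$ of mixed characteristic with perfect residue
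field. The natural candidates on $\PP$ are the holonomic $F$-complexes of
$\D^\dagger_{\PP,\Q}$-modules, and their stability is the subject of the conjectures
\cite[5.3.6]{Ber02}. The overholonomic complexes of \cite{Car09a} have the
stability properties predicted there, and Caro and Tsuzuki showed that they include
the overconvergent $F$-isocrystals \cite{CT}. The problem is therefore to show
that holonomic $F$-complexes are overholonomic.

Caro solved it for projective $\PP$ in \cite{Car11}. His main theorem
\cite[2.1.1]{Car11} says that, if $\PP$ is proper and $T$ is an ample divisor of its
special fibre, then a coherent $F$-complex of $\D^\dagger_\PP(\hdag T)_\Q$-modules which is
holonomic outside $T$ is overholonomic. Such a complex is generically given by
convergent isocrystals on its support $X$. When $X$ is smooth, a criterion of
Berthelot shows that these isocrystals are overconvergent, and \cite{CT} applies.
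The difficulty comes from the singularities of $X$. To get around them, Caro maps an
open subset of $\PP$ to affine space by a finite \'etale morphism. This morphism
need not extend to $\PP$, so the direct image is built by hand on global sections.
That requires growth estimates in weakly completed rings of differential operators,
Noot-Huyghe's comparison theorem and theorem A, and the theory of overcoherent
isocrystals on varieties with singular compactification. Ampleness is needed for
Noot-Huyghe's theorems.

The present proof uses none of these tools. In the first part we work locally on
$\PP$ and choose a finite, generically \'etale morphism $X\to S=\A^d_k$. This allows
us to regard our module $\E$ as living on $S\times\bP^n_k$. The projection $q$ to $S$ is
proper, so $q_+\E$ is coherent, and after localization along a divisor of $S$ it is an
overconvergent $F$-isocrystal. It remains to go back from $q_+\E$ to $\E$. We show
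in \ref{split} that, after this localization,
\[
\E \text{ is a direct summand of } \RG{X}\,q^!q_+\E .
\]
The reason is that the diagonal is open and closed in $X\times_SX$ away from the
ramification locus. The verification is formal and needs no finiteness property of $\E$.

In the second part, an induction on $\dim X$ gives Caro's theorem with no
properness or ampleness hypothesis (see \ref{main}), together with its variant for
complexes with finite extraordinary fibres. Holonomic and overholonomic
$F$-complexes thus coincide on every smooth formal $\V$-scheme. We have not found
this statement in the literature beyond curves \cite{CT} and the projective case.

The induction on the support and the idea of pushing forward to a smooth variety
come from \cite{Car11}. So does the use of the theorems of Berthelot and
Caro--Tsuzuki, which we apply only on affine space. For a finite \'etale cover $a$,
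it is classical that a sheaf is a summand of its image under $a^*a_*$; a version for
complexes already known to be overholonomic is in \cite[\S4.5]{Laz}. A splitting
with the two functors in the other order underlies Caro's descent along alterations
\cite[6.1.4]{Car06a}. Finally, the addition of large $p$-th powers in \ref{noether}
is a known device for constructing \'etale maps to affine space (see \cite{Ked}, \cite{Ach}).

\bigskip
\noindent{\bf Notations.}
The residue field of $\V$ is $k$, of characteristic $p$, and its fraction field is $K$.
Frobenius structures refer to a fixed power $F$ of Frobenius and to a fixed lifting of it to $\V$.

$\bullet$ Formal schemes are smooth, separated and of finite type over $\V$. They are
written $\PP,\QQ,\dots$, and their special fibres $P,Q,\dots$. Closed subsets carry the
reduced structure. A divisor is identified with its support and may be empty.
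We put $\dim\emptyset=-1$.

$\bullet$ For a divisor $T$ of $P$ we write $\Dcoh(\PP,T)$ for
$\Dcoh(\D^\dagger_\PP(\hdag T)_\Q)$, and we omit $T$ when it is empty. The support of a
complex is the union of the supports of its cohomology sheaves.

\section{Overholonomicity and finite projections of the support}

The goal of this part is the generic statement \ref{generic}.

\subsection{Results used}

We list everything that we need from the theory of arithmetic $\D$-modules.
None of it relies on \cite{Car11}.

\begin{vide}[Coherent and quasi-coherent complexes]\label{coh}
Let $LD(\PP)$ be Berthelot's category
$\underrightarrow{LD}^{\mathrm b}_{\Q,\mathrm{qc}}(\widehat{\D}^{(\bullet)}_\PP)$ of
quasi-coherent complexes. A morphism $f\colon\PP'\to\PP$ induces functors $f_+$ and $f^!$
between these categories, compatible with composition and with $F^*$.
As usual we view each $\Dcoh(\PP,T)$ as a full triangulated subcategory of $LD(\PP)$,
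compatibly with $f_+$ and $f^!$ (see \cite[\S4]{Ber02}, \cite[\S1]{Car09a}). The functor
$\varinjlim\colon LD(\PP)\to D(\D^\dagger_{\PP,\Q})$ gives back the underlying complex.
If a complex of $\Dcoh(\PP,T)$ is also $\D^\dagger_{\PP,\Q}$-coherent, the two resulting
objects of $LD(\PP)$ are isomorphic \cite[\S3.5]{Car16}.
\begin{enumerate}
\item[(a)] For divisors $T\subset T'$, the localization functor $(\hdag T')$ maps
$\Dcoh(\PP,T)$ to $\Dcoh(\PP,T')$. There it is a flat extension of scalars, and it
commutes with $F^*$. An object of $\Dcoh(\PP,T)$ which vanishes outside $T$ is zero
\cite[4.3.10--12]{Ber96}.
\item[(b)] If $f$ is proper and $f^{-1}(T)$ is a divisor, then $f_+$ maps
$\Dcoh(\PP',f^{-1}(T))$ to $\Dcoh(\PP,T)$. If $f$ is finite \'etale, then $f_+=f_*$ on
coherent $\D^\dagger_{\PP',\Q}$-modules (\cite[\S4.3]{Ber02}, \cite[\S1]{Car09a}).
\item[(c)] (Berthelot--Kashiwara.) If $f$ is a closed immersion and $f^{-1}(T)$ is a divisor,
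then $f_+$ and $f^!$ are quasi-inverse equivalences between $\Dcoh(\PP',f^{-1}(T))$ and the
objects of $\Dcoh(\PP,T)$ supported in $P'$. These equivalences commute with the functors $\HH^j$
(\cite[5.3.3]{Ber02}, \cite[\S5]{Car16}).
\end{enumerate}
\end{vide}

\begin{vide}[Local cohomology and base change]
For a closed subset $Z$ of $P$ and $\E\in LD(\PP)$ there is a localization triangle
$\RG{Z}\E\to\E\to\E(\hdag Z)\xrightarrow{+1}$, compatible with $F^*$.
By \cite[2.2.8, 2.2.18, 2.2.16]{Car04} (see also \cite{Car16}), we have isomorphisms
\begin{equation}\label{comm}
\RG{Z}\RG{Z'}\cong\RG{Z\cap Z'},\qquad
f^!\RG{Z}\cong\RG{f^{-1}(Z)}f^!,\qquad
\RG{Z}f_+\cong f_+\RG{f^{-1}(Z)},
\end{equation}
and Mayer--Vietoris triangles
\begin{equation}\label{MV}
\RG{Z\cap Z'}\E\to\RG{Z}\E\oplus\RG{Z'}\E\to\RG{Z\cup Z'}\E\xrightarrow{+1}.
\end{equation}
If $f\colon \PP'\to\PP$ is a closed immersion, then by \cite[1.15]{Car09a} (compare \cite[4.4.5]{Ber02})
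\begin{equation}\label{closed}
\RG{P'}\E\cong f_+f^!\E .
\end{equation}
Finally, let $\QQ=\cS\times\widehat{\bP}^n_\V$, and let $q\colon\QQ\to\cS$ and
$p_1,p_2\colon\QQ\times_\cS\QQ\to\QQ$ be the projections. The base change theorem
\cite[5.7]{Abe} gives an isomorphism of functors on $LD(\QQ)$:
\begin{equation}\label{bc}
q^!q_+\cong p_{1+}p_2^! .
\end{equation}
\end{vide}

\begin{vide}[Overholonomic complexes]\label{ovhol}
A complex of $\Dcoh(\PP)$ is \emph{overcoherent} if it remains coherent over $\D^\dagger_\Q$
after a smooth inverse image followed by a localization along a divisor. It is
\emph{overholonomic} if it remains coherent after any finite sequence of smooth inverse
images, localizations along divisors and dualities \cite[3.1]{Car09a}. An object of
$\Dcoh(\PP,T)$ is called overholonomic if its underlying complex of
$\D^\dagger_{\PP,\Q}$-modules is so.

It follows from the definition that overholonomicity is local on $\PP$ and passes to
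shifts, cones and direct summands. In particular, a bounded complex with overholonomic
cohomology sheaves is overholonomic. By \cite[\S3]{Car09a}, overholonomicity is preserved by
duality, by $\RG{Z}$ and $(\hdag Z)$, by $f^!$ for any $f$, and by $f_+$ for proper $f$.
\end{vide}

\begin{vide}[Two finiteness conditions]\label{cond}
Consider the following conditions on $\E\in F\text{-}\Dcoh(\PP)$.
\begin{enumerate}
\item[(H)] $\E$ is \emph{holonomic}, i.e.\ its cohomology sheaves are holonomic $F$-modules.
\item[(Fib)] $\E$ has \emph{finite extraordinary fibres}, i.e.\ for every lifting $i_x$ of
the inclusion of a closed point, the cohomology of $i_x^!\E$ is finite dimensional over $K$.
\end{enumerate}
Each of them is local and has the following properties.
\begin{enumerate}
\item[(a)] If it holds for two terms of a distinguished triangle of $F$-complexes, it holds for the third.
\item[(b)] It holds for overholonomic $F$-modules.
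\item[(c)] If it holds for $\E$, and $\E$ is supported in a smooth closed formal subscheme
$v\colon\Y\hookrightarrow\PP$, then the $\HH^j(v^!\E)$ are $\OO_{\Y,\Q}$-coherent on a dense open subset of $Y$.
\end{enumerate}
For (H), see \cite[5.3.5]{Ber02} and \cite[1.14, 2.5]{Car09a}. For (Fib), property (a) is
clear, (b) follows from \ref{ovhol}, and (c) is \cite[1.3.2, 1.3.4]{Car09b}.
\end{vide}

\begin{vide}[The theorems of Berthelot and Caro--Tsuzuki]\label{CT}
Let $D$ be a divisor of the special fibre of a formal scheme $\cS$, and let $\M$ be a coherent
$F$-$\D^\dagger_\cS(\hdag D)_\Q$-module which is $\OO_{\cS,\Q}$-coherent outside $D$.
By Berthelot's criterion \cite[2.2.12]{Car06b}, $\M$ is $\OO_\cS(\hdag D)_\Q$-coherent.
Equivalently, $\M=\mathrm{sp}_*(M)$ for an $F$-isocrystal $M$ on $S\setminus D$ overconvergent
along $D$. By \cite[2.3.13]{CT}, such a module is overholonomic. Neither theorem requires
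$\cS$ to be proper. We use them for $\cS=\widehat{\A}^d_\V$.
\end{vide}

\subsection{Splitting along the diagonal}

Here $\cS=\widehat{\A}^d_\V$, $\QQ=\cS\times\widehat{\bP}^n_\V$, and $q\colon\QQ\to\cS$ is the
projection. We fix a divisor $T$ and a closed subset $X$ of $Q$ such that $X\setminus T\to S$
is \'etale. The singularities of $X$ along $T$ are arbitrary.

\begin{prop}\label{split}
Let $\FF\in LD(\QQ)$ satisfy $\RG{X}\FF\riso\FF$ and $\RG{T}\FF=0$. Then $\FF$ is a direct
summand of $\RG{X}q^!q_+\FF$.
\end{prop}

\begin{proof}
Put $W=p_1^{-1}(X)\cap p_2^{-1}(X)$, the closed subset underlying $X\times_SX$.
By \eqref{comm}, the hypotheses give
\begin{equation}\label{hyp}
\RG{p_2^{-1}(X)}p_2^!\FF\cong p_2^!\FF,\qquad \RG{p_2^{-1}(T)}p_2^!\FF=0 .
\end{equation}
From \eqref{bc}, \eqref{comm} and \eqref{hyp} we get
\begin{equation}\label{W}
\RG{X}q^!q_+\FF\cong p_{1+}\RG{p_1^{-1}(X)}p_2^!\FF\cong p_{1+}\RG{W}p_2^!\FF .
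\end{equation}
Let $\delta\colon\QQ\hookrightarrow\QQ\times_\cS\QQ$ be the diagonal. As $X\setminus T$ is
\'etale over $S$, the set $\delta(X\setminus T)$ is open in $W$. Let $Z$ be its complement in $W$.
Then $W=\delta(X)\cup Z$ and $\delta(X)\cap Z=\delta(X\cap T)\subset p_2^{-1}(T)$.
Hence $\RG{\delta(X)\cap Z}\,p_2^!\FF=0$ by \eqref{hyp}, and \eqref{MV} yields
\[
\RG{W}p_2^!\FF\cong\RG{\delta(X)}p_2^!\FF\oplus\RG{Z}p_2^!\FF .
\]
Since $\delta(X)=\delta(Q)\cap p_2^{-1}(X)$, formulas \eqref{hyp} and \eqref{closed} identify the
first summand with
\[
\RG{\delta(Q)}p_2^!\FF\cong\delta_+\delta^!p_2^!\FF\cong\delta_+\FF .
\]
Its image under $p_{1+}$ is $\FF$, and we conclude by \eqref{W}.
\end{proof}

\begin{coro}\label{ascent}
Let $\FF\in\Dcoh(\QQ,T)$ be supported in $X$. If $q_+\FF$ is overholonomic, so is $\FF$.
\end{coro}

\begin{proof}
We have $\FF\riso\FF(\hdag T)$, i.e.\ $\RG{T}\FF=0$. If $H$ is a divisor containing $X$, then
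$\FF(\hdag H)\cong\FF(\hdag (T\cup H))$ is zero by \ref{coh}(a), so $\RG{H}\FF\riso\FF$.
As $X$ is a finite intersection of such divisors, $\RG{X}\FF\riso\FF$.
Thus \ref{split} applies. Applying $\varinjlim$, we see that the complex $\FF$ is a direct summand of
$\RG{X}q^!q_+\FF$, which is overholonomic by \ref{ovhol}.
\end{proof}

\subsection{Generic overholonomicity}

In this section $\PP$ is affine and connected, and $T$ is the divisor of a nonzero function
$f$ on $P$. We fix a closed subset $X$ of $P$, of dimension $d\geq0$, with no irreducible
component contained in $T$. If $d=0$, we assume that $T$ is empty.

\begin{lemm}\label{noether}
There are a morphism $\phi\colon P\to S=\A^d_k$ and a divisor $D$ of $S$ such that
$\phi|X$ is finite and surjective, $\phi|X$ is \'etale over $S\setminus D$, and $T\subset\phi^{-1}(D)$.
\end{lemm}

\begin{proof}
If $d=0$, take $D=\emptyset$; this works because $k$ is perfect. Suppose $d\geq1$ and write
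$X=\Spec A$. The image of $f$ in $A$ is not a zero divisor. By Noether normalization relative
to the ideal $fA$ \cite[Theorem 13.3]{Eis}, $A$ is finite over a polynomial subring
$B=k[s_1,\dots,s_d]$ with $s_1\in fA$.

Since $k$ is perfect, there are $y_1,\dots,y_d$ in the total ring of fractions of $A$ whose
differentials form a basis of $\Omega^1_{X/k}$ at the generic point of each $d$-dimensional
component. After multiplying them by $(fc)^p$, where $c$ is a common denominator, we may
assume $y_i\in fA$. Let $e_1,\dots,e_m$ generate the $B$-module $A$, and write
$y_ie_j=\sum_lb_{ijl}e_l$ with $b_{ijl}\in B$. Choose a positive multiple $N$ of $p$ larger than the total
degrees of all the $b_{ijl}$, and set
\[
t_i=s_i^N+y_i .
\]
Then $s_i^Ne_j=t_ie_j-\sum_lb_{ijl}e_l$. By induction on the total degree in the $s_i$, the
elements $s_1^{\alpha_1}\cdots s_d^{\alpha_d}e_j$ with all $\alpha_i<N$ generate $A$ over
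$k[t_1,\dots,t_d]$. So $t=(t_1,\dots,t_d)\colon X\to S$ is finite, and it is surjective because $\dim X=d$.
Its generic fibre is reduced and consists of the generic points of the $d$-dimensional
components. As $dt_i=dy_i$, this fibre is \'etale. Hence $t$ is \'etale over the complement of
a divisor $D$, which we choose to contain the hyperplane $t_1=0$.

Finally $t_1\in fA$, so we can lift the $t_i$ to functions on $P$, the first of which is
divisible by $f$. These lifts define $\phi$, and $T\subset\phi^{-1}(D)$.
\end{proof}

\begin{prop}\label{generic}
Let $\E\in F\text{-}\Dcoh(\PP,T)$ be supported in $X$ and satisfy {\rm(H)} or {\rm(Fib)}
outside $T$. There is a divisor $T'\supset T$ with $\dim(X\cap T')<d$ such that the
cohomology sheaves of $\E(\hdag T')$ are overholonomic.
\end{prop}

\begin{proof}
1) {\it Choice of $T'$.}
Take $\phi$ and $D$ as in \ref{noether}, and lift $\phi$ to a morphism
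$\phi\colon\PP\to\cS=\widehat{\A}^d_\V$. Put $T'=\phi^{-1}(D)$. As $\phi|X$ is finite and surjective,
$T'$ is a divisor and $\dim(X\cap T')<d$. All this remains true when $D$ is enlarged.

The scheme $Y=X\setminus T'$ is finite \'etale over $S\setminus D$, hence smooth and affine. Lift its
inclusion to a closed immersion of smooth formal schemes $v\colon\Y\hookrightarrow\U=\PP\setminus T'$.
The morphism $a=\phi\circ v\colon\Y\to\cS\setminus D$ is finite \'etale, since its reduction is.
By \ref{cond}(c), the modules $\G^j=\HH^j(v^!(\E|\U))$ are $\OO_{\Y,\Q}$-coherent outside a closed subset of
$Y$ of dimension $<d$. We enlarge $D$ so that it contains the image of this subset. The
$\G^j$ are then $\OO_{\Y,\Q}$-coherent on all of $\Y$.

Fix $j$ and put $\E'=\HH^j(\E(\hdag T'))$. This is a coherent $F$-$\D^\dagger_\PP(\hdag T')_\Q$-module
supported in $X$, and $v^!(\E'|\U)\cong\G^j$ by \ref{coh}(c).

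2) {\it Passage to a proper projection.}
Choose a closed immersion $\iota\colon\PP\hookrightarrow\widehat{\A}^n_\V$, and consider
\[
\PP\xrightarrow{\ u=(\phi,\iota)\ }\cS\times\widehat{\A}^n_\V\ \subset\
\QQ=\cS\times\widehat{\bP}^n_\V\xrightarrow{\ q\ }\cS .
\]
The morphism $u$ is a closed immersion and $u^{-1}(D\times\A^n_k)=T'$. So $u_+\E'$ is a coherent
$F$-module with overconvergent singularities along $D\times\A^n_k$, supported in $u(X)$.
Since $X$ is finite over $S$, the set $u(X)$ is closed in $Q$. Let $\FF$ be the extension of the
sheaf $u_+\E'$ by zero to $\QQ$. It is a coherent $F$-$\D^\dagger_\QQ(\hdag q^{-1}(D))_\Q$-module, as one
sees on the two open sets $\cS\times\widehat{\A}^n_\V$ and $\QQ\setminus u(X)$.

3) {\it The complex $q_+\FF$ is overholonomic.}
By \ref{coh}(b) it belongs to $F\text{-}\Dcoh(\cS,D)$. The composite $u\circ v$ defines a closed
immersion $w\colon\Y\hookrightarrow\QQ\setminus q^{-1}(D)$ with $q\circ w=a$. Outside $q^{-1}(D)$ we have
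$\FF\cong w_+\G^j$ by \ref{coh}(c). Therefore
\[
(q_+\FF)|(\cS\setminus D)\cong a_+\G^j\cong a_*\G^j ,
\]
which is $\OO_{\cS\setminus D,\Q}$-coherent. By \ref{CT}, the cohomology sheaves of $q_+\FF$ are
overholonomic, and hence so is $q_+\FF$.

4) {\it Conclusion.}
Corollary \ref{ascent}, applied to $u(X)$ and $q^{-1}(D)$, shows that $\FF$ is overholonomic.
By \ref{ovhol}, the same holds for its restriction $u_+\E'$ and for $\E'\cong u^!u_+\E'$.
\end{proof}

\section{Stability of holonomicity}

\subsection{Berthelot's conjectures on smooth formal schemes}

The next theorem contains \cite[2.1.1 and 2.1.4]{Car11}, where $\PP$ is proper and $T$ is ample.
It implies Conjecture D of \cite[5.3.6]{Ber02}.

\begin{theo}\label{main}
Let $\PP$ be a smooth formal $\V$-scheme, $T$ a divisor of $P$, and
$\E\in F\text{-}\Dcoh(\D^\dagger_\PP(\hdag T)_\Q)$. If $\E|(\PP\setminus T)$ is holonomic, or if it has
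finite extraordinary fibres, then $\E$ is an overholonomic $F$-complex of $\D^\dagger_{\PP,\Q}$-modules.
\end{theo}

\begin{proof}
We argue by induction on the dimension $d$ of the support $X$ of $\E$, for all $\PP$ and $T$ at once.
If $X$ is empty there is nothing to prove. By \ref{coh}(a), $\E$ vanishes on the complement of
the closure of $X\setminus T$. So no irreducible component of $X$ lies in $T$. If $d=0$, this
means that $\E$ vanishes near $T$, and we replace $\PP$ by $\PP\setminus T$. As the assertion
is local, we may also assume that $\PP$ is affine and connected and that $T$ is principal.

Proposition \ref{generic} now gives a divisor $T'\supset T$. Consider the triangle of $F$-complexes
\[
\RG{T'}\E\to\E\to\E(\hdag T')\xrightarrow{+1}.
\]
Its third term has overholonomic cohomology sheaves. It is therefore overholonomic, and it
satisfies both (H) and (Fib) by \ref{cond}(a),(b). It is $\D^\dagger_{\PP,\Q}$-coherent and unchanged by
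$(\hdag T)$, so it belongs to $\Dcoh(\PP,T)$ by \ref{coh}(a).

It follows that $\RG{T'}\E$ belongs to $F\text{-}\Dcoh(\PP,T)$. By \ref{cond}(a), it satisfies
outside $T$ the same condition as $\E$. Its support lies in $X\cap T'$, which has dimension $<d$.
By induction it is overholonomic, and the triangle shows that $\E$ is too.
\end{proof}

\begin{rema}
The Frobenius structure plays no role in \ref{split} and \ref{ascent}. It is essential in \ref{CT},
and it cannot be removed from \ref{main} (see \cite[2.1.2]{Car11}). We neither use nor reprove the
description without Frobenius structure of certain overcoherent isocrystals given in \cite[1.3.7]{Car11}.
\end{rema}

\begin{coro}\label{equiv}
Let $\PP$ be a smooth formal $\V$-scheme and $\E\in F\text{-}\Dcoh(\D^\dagger_{\PP,\Q})$.
The following are equivalent:
\begin{enumerate}
\item[(1)] $\E$ is holonomic;
\item[(2)] $\E$ has finite extraordinary fibres;
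\item[(3)] $\E$ is overcoherent;
\item[(4)] $\E$ is overholonomic.
\end{enumerate}
\end{coro}

\begin{proof}
Theorem \ref{main} with $T=\emptyset$ gives $(1)\Rightarrow(4)$ and $(2)\Rightarrow(4)$.
The implication $(4)\Rightarrow(3)$ holds by definition, and $(3)\Rightarrow(2)$ holds because
extraordinary inverse images preserve overcoherence \cite[3.1.7]{Car04}. Finally, assume (3).
Smooth inverse images and localizations along divisors are exact, so each $\HH^j(\E)$ is
overcoherent. By the implications already proved it is overholonomic, hence holonomic by \ref{cond}(b).
\end{proof}

In particular we obtain Conjectures A and B of \cite[5.3.6]{Ber02}.

\begin{coro}\label{stab}
On smooth formal $\V$-schemes, holonomic $F$-complexes are preserved by $f^!$ for every morphism $f$,
by $f_+$ for every proper morphism $f$, by $\RG{Z}$ and $(\hdag Z)$ for every closed subset $Z$, and by the
internal tensor product.
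\end{coro}

\begin{proof}
All but the last assertion follow from \ref{equiv} and \ref{ovhol}. Up to a shift, the internal
tensor product is the extraordinary inverse image of the external one by the diagonal, and the
external product preserves holonomicity \cite[5.3.5(v)]{Ber02}.
\end{proof}

\subsection{The six operations on varieties}

\begin{vide}
Let $Y$ be a $k$-variety which admits an immersion into a proper smooth formal $\V$-scheme $\PP$,
for instance a quasi-projective variety. Write $Y=X\setminus Z$ with $X$ and $Z$ closed in $P$.
Following \cite[\S2.2]{Car11}, let $F\text{-}D^{\mathrm b}_{\mathrm{hol}}(Y/K)$ be the category of holonomic
$F$-complexes $\E$ on $\PP$ which are supported in $X$ and satisfy $\E\riso\E(\hdag Z)$.
By \ref{equiv}, it equals the category of overholonomic $F$-complexes on $Y$.
The results known for the latter (\cite[\S4]{Car09a}, \cite{CT}, \cite[\S1.1]{AC}) therefore apply.
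The category depends only on $Y$, up to canonical equivalence. It is stable under duality and tensor
product, and each morphism $b$ of such varieties induces functors $b_+$, $b_!$, $b^+$ and $b^!$
between these categories.
\end{vide}

\end{document}
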